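\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Algo}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand\eps{\varepsilon}
\newcommand\Erw{\mathrm{E}}
\newcommand\pr{\mathrm{P}}
\newcommand\Po{\mathrm{Po}}
\newcommand\cL{\mathcal{L}}
\newcommand\Drift{\texttt{Drift}}
\newcommand\Fix{\texttt{Fix}}
\newcommand\whp{w.h.p.}

\begin{document}
\title{\bf Solving Random $k$-SAT up to the Rigidity Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial time algorithm that satisfies a random $k$-SAT formula with $n$ variables and $m$ clauses with high probability whenever
$m/n\le\frac{2^k}{k}(\ln k+\ln\ln k+1-\eps_k)$, where $\eps_k\to0$.
This density lies beyond the clustering and shattering thresholds.
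The previous record was $(1-\eps_k)2^k\ln(k)/k$ [Coja-Oghlan, SIAM J.\ Comput.\ 2010].
We also prove that all three terms are optimal for low degree polynomials, which were known to fail only beyond $4.911\cdot2^k\ln(k)/k$ [Bresler and Huang, FOCS 2021].
\end{abstract}

\section{Introduction}

\subsection{Solving random $k$-SAT}

Let $\Phi$ be a formula on a set $V$ of $n$ variables whose $m$ clauses are independent, uniformly random $k$-tuples of literals.
Here $k$ is a large constant, and an event holds \emph{with high probability} (\whp) if its probability tends to one as $n\to\infty$.
The formula is satisfiable \whp\ up to density $m/n=2^k\ln2-O(1)$~\cite{DSS}, but efficient algorithms stop far earlier.
Since 2009 the best one has been Coja-Oghlan's \Fix~\cite{CO}, which reaches $(1-\eps_k)2^k\ln(k)/k$ for some $\eps_k\to0$.
Write
$$r_k(c)=\frac{2^k}{k}\,(\ln k+\ln\ln k+c).$$

\begin{theorem}\label{Thm_alg}
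There are a sequence $\eps_k\to0$ and a randomized algorithm \Drift, running in time $O(n^2)$ for each fixed $k$, that finds a satisfying assignment of $\Phi$ \whp\ if $m/n\le r_k(1-\eps_k)$.
\end{theorem}

A matching bound for all polynomial time algorithms would imply P$\ne$NP.
We prove one for the low degree algorithms studied by Bresler and Huang~\cite{BH}, which can simulate \Fix, local algorithms and message passing with a bounded number of rounds.
A map $f$ from formulas to $\mathbb R^V$ has \emph{degree $D$} if it is a sum of maps that each depend on at most $D$ clauses.
This covers all polynomials of degree $D$ in the indicators of the literals.
The map may also depend on an independent random seed.
We say that $f$ \emph{$\eta$-solves} $\Phi$ if some $\sigma\in\{\pm1\}^V$ violates at most $n/k^2$ clauses and has $\sigma_xf_x(\Phi)\ge1$ for all but $\eta n/(k\ln k)$ variables $x$.

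\begin{theorem}\label{Thm_ld}
For every $\eps>0$, every sufficiently small $\eta>0$ and all sufficiently large $k$, the following holds for $m=\lfloor rn\rfloor$ with $r>0$ fixed.
\begin{enumerate}
\item If $r\le r_k(1-\eps)$ and $D\to\infty$, then some $f$ of degree $D$ with $\Erw\|f\|^2\le4n$ $\eta$-solves $\Phi$ \whp
\item If $r\ge r_k(1+\eps)$ and $D,\Gamma\ge1$, then every $f$ of degree $D$ with $\Erw\|f\|^2\le\Gamma n$ $\eta$-solves $\Phi$ with probability $O((\Gamma D/n)^{1/4})$.
\end{enumerate}
\end{theorem}

Bresler and Huang conjectured that low degree polynomials fail at density $\kappa2^k\ln(k)/k$ for every $\kappa>1$.
The second part confirms this, with the proviso that we tolerate errors in a fraction of order $1/(k\ln k)$ of the variables rather than $1/k$.
Both theorems concern large $k$ only, and the constant in the running time grows very quickly with $k$.

\subsection{A digression: clustering and rigidity}

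Near density $2^k\ln(k)/k$ the set of solutions breaks into many distant pieces.
This was predicted by statistical physicists~\cite{KMRSZ} and proved by Achlioptas and Coja-Oghlan~\cite{AC}, and it is the usual explanation for the failure of algorithms.
Wang, Yin, Yu and Zhang~\cite{WYYZ} recently separated several transitions on the scale $r_k(c)$.
\emph{Clustering}, in the sense of reconstruction, sets in at $c\approx0.871$.
\emph{Shattering} into regions of exponentially small mass holds for $c\ge\ln(34/13)\approx0.961$.
\emph{Rigidity}, where reversing a typical variable of a typical solution requires $\Omega(n)$ further changes, sets in at $c=1+o(1)$.

Thus \Drift\ succeeds in a range where the solution space is provably shattered, and the low degree threshold agrees with rigidity rather than clustering.
The algorithm can pass the clustering threshold because it does not work with uniformly random solutions.
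Our proofs use none of the results just quoted.

\subsection{Related work}

Table~\ref{Table} lists the bounds closest to ours.
The lower bound of~\cite{BH} uses the overlap gap property introduced by Gamarnik and Sudan~\cite{GS}.
Huang and Sellke~\cite{HS} strengthened it to vanishing success probability for all degrees $o(n)$.

\begin{table}[h]\centering
\begin{tabular}{|l|c|c|}\hline
Result&Density $m/n$&Ref., year\\\hline
Shortest clause with backtracking succeeds&$\sim1.817\cdot2^k/k$&\cite{FS}, 1996\\
\Fix\ succeeds&$(1-\eps_k)2^k\ln(k)/k$&\cite{CO}, 2010\\
\Drift\ succeeds&$r_k(1-\eps_k)$&Theorem~\ref{Thm_alg}\\\hline
Low degree polynomials fail&$r_k(1+\eps)$&Theorem~\ref{Thm_ld}\\
Low degree polynomials fail&$\sim4.911\cdot2^k\ln(k)/k$&\cite{BH}, 2021\\\hline
\end{tabular}
\caption{Algorithms and barriers for random $k$-SAT}\label{Table}
\end{table}

The algorithm of~\cite{WYYZ} connects two given solutions by local updates below the clustering threshold, but it does not find a solution.
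Galanis and Zhang~\cite{GZ} sample colourings of random graphs down to the non-reconstruction scale by inserting edges one at a time.
They outline an extension to NAE-$k$-SAT, where the relevant density is half of ours.
The idea of postponing clustering by biasing the measure on solutions comes from physics.
In particular, Budzynski and Semerjian~\cite{BS} argued non-rigorously that a bias raises the constant $0.871$ to $0.977$ for hypergraph bicolouring.
Weighted partial assignments appear in~\cite{MMW}, and the planted model is central to~\cite{AC}.

\subsection{Techniques and outline}

Pick a random assignment and discard the clauses it violates.
What remains is a planted formula together with a sample from its posterior distribution.
Suppose that local resampling carries this sample a linear distance away.
Then almost all discarded clauses become satisfied, simply because the resampling never looked at them.
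So search reduces to non-reconstruction in a planted model, and we are free to choose the model.

We leave a few variables unassigned, and give weight $1/2$ to a clause that relies on exactly two of them.
For this weight the tree recursion has a logarithmic moment that is controlled by a mutual information.
This yields non-reconstruction for every $c<1$.
The few clauses that remain violated are repaired by forcing trees as in~\cite{Sem,WYYZ}, combined with a matching as in the last phase of \Fix.

A low degree algorithm produces a long path of solutions with short steps.
As in~\cite{BH}, we compare the entropy of points on this path with the weight of the clauses they exclude.
Two new ingredients make the comparison sharp.
A multiscale last-exit rule selects the points so that flipping a variable again pays for its own entropy.
Moreover, short steps force the implications between newly flipped variables to be nearly acyclic, which leaves an entropy of $1-c$ per flip.

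Section~\ref{Sec_alg} describes the algorithm, Sections~\ref{Sec_drift} and~\ref{Sec_repair} analyze it, and Section~\ref{Sec_ld} proves Theorem~\ref{Thm_ld}.

\section{Preliminaries and notation}

Given a constant $\gamma>0$, define $\omega>1$, $\nu$ and $\bar m$ by
\begin{equation}\label{eqomega}
k\omega e^{-\omega}=e^{-\gamma},\qquad \nu=\frac n{k\omega},\qquad \bar m=\frac{2^k\omega n}k=2^k\omega^2\nu .
\end{equation}
Then $\bar m/n=r_k(\gamma+o(1))$.
We take $k$ large given $\gamma$, and $n$ large given $k$.
A term $o(1)$ vanishes as first $n\to\infty$ and then $k\to\infty$.
Constants in $O_k(\cdot)$ and $\Omega_k(\cdot)$ may depend on everything except $n$, $D$ and $\Gamma$.

The \emph{weight} of a set $\mathcal C$ of possible clauses is $\bar m|\mathcal C|/(2n)^k$.
A \emph{Poisson formula} has $\Po(\bar m)$ random clauses, so the numbers of clauses in disjoint sets are independent Poisson variables whose means are the weights.
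Two variables are adjacent if they share a clause.
A Poisson or binomial variable $Z$ with mean $\lambda$ satisfies
\begin{equation}\label{eqtails}
\pr[Z\ge t]\le(e\lambda/t)^t,\qquad \pr[Z\le t]\le\exp\big(zt-(1-e^{-z})\lambda\big)\qquad(t,z>0).
\end{equation}
We also use Harris' inequality: increasing events in a product space are positively correlated.

\begin{lemma}\label{Lem_exp}
\textup{W.h.p.} the union of two independent Poisson formulas has the following property.
For all $1\le j\le n/k$ and any $j$ variables, fewer than $j$ clauses have at least $k/2$ entries among these variables.
\end{lemma}
\begin{proof}
By~(\ref{eqtails}) the failure probability is at most
$\sum_j\big(2e^22^k(\bar m/n)(j/n)^{k/2-2}\big)^j$, which tends to $0$.
\end{proof}

Finally, we use the Efron--Stein inequality and the orthogonal decomposition $f=\sum_Sf_S$ of a function of independent coordinates~\cite[Chapter~8]{OD}.
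If $u^{(i)}$ is $u$ with coordinate $i$ redrawn, and $u'$ is $u$ with each coordinate redrawn with probability $\vartheta$, then
\begin{equation}\label{eqES}
\sum_i\Erw\|f(u)-f(u^{(i)})\|^2=2\sum_S|S|\,\Erw\|f_S\|^2,\qquad
\Erw\|f(u)-f(u')\|^2\le2\vartheta\sum_S|S|\,\Erw\|f_S\|^2.
\end{equation}

\section{The algorithm \Drift}\label{Sec_alg}

Fix $0<\gamma<1$.
We show that \Drift\ satisfies a Poisson formula $\Phi$ \whp\ if $k$ is large.
The algorithm uses constants $\xi=\xi(\gamma)\in(0,1)$ and $r,K$ depending on $k$, which are chosen in Section~\ref{Sec_drift}.

A \emph{state} is a map $\tau:V\to\{1,-1,*\}$, under which each literal is true, false or a \emph{star}.
Let $p=\xi/(k\omega)$, $\pi(*)=p$ and $\pi(\pm1)=(1-p)/2$.
For a clause $C$ with $j$ star entries put
$$\psi_C(\tau)=\begin{cases}1&\text{if $C$ has a true literal,}\\
1-2^{1-j}&\text{if $C$ has no true literal and $j\ge1$,}\\0&\text{otherwise.}\end{cases}$$

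\begin{Algo}\upshape\Drift$(\Phi)$. The algorithm reports failure whenever a step cannot be carried out.
\begin{itemize}
\item[1a.] Draw $\tau^0$ from $\pi^{\otimes V}$. Keep each clause $C$ with probability $\psi_C(\tau^0)$, and discard it otherwise. Let $\Psi$ be the kept formula. With $y(\tau)$ the fraction of stars, let
$$\mu(\tau)\propto\exp\Big(-\frac{\omega n}k(1-y(\tau))^k\Big)\prod_{x\in V}\pi(\tau_x)\prod_{C\in\Psi}\psi_C(\tau).$$
\item[1b.] Call $v$ \emph{tame} if at most $K$ variables lie within distance $2r$ of $v$ in $\Psi$. Give each variable a Poisson clock of rate one. Start from $\tau^0$ and run for $400$ time units. When a tame $v$ rings, redraw the variables at distance less than $r$ from $v$ according to $\mu$, conditioned on all others. Let $\tau$ be the result.
\end{itemize}
\end{Algo}

\begin{proposition}\label{Prop_drift}
The pairs $(\Psi,\tau)$ and $(\Psi,\tau^0)$ have the same distribution.
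\textup{W.h.p.} at least $n/10$ variables take opposite values $\pm1$ under $\tau^0$ and $\tau$.
\end{proposition}

Phase~2 assigns the stars of $\tau$. It adds dummy clauses to make the discarded part easier to analyze.

\begin{itemize}
\item[2a.] Draw a new Poisson formula $\Phi'$ and keep each of its clauses $C$ with probability $\psi_C(\tau^0)$. Let $\Pi$ consist of these and the clauses discarded in Step~1a.
\item[2b.] Call a clause \emph{residual} if it lies in $\Psi$ and has no true literal under $\tau$, or lies in $\Psi\cup\Pi$ and has at least $k/2$ star entries. Cut each residual clause down to its first two star entries and solve the resulting 2-SAT formula. Let $\sigma$ be $\tau$ with the stars set accordingly.
\end{itemize}

Note that $\Pi$ is a Poisson formula independent of $(\Psi,\tau^0,\tau)$.
Let $V'$ be the set of variables that are not stars under $\tau$.
A clause of $\Psi\cup\Pi$ is \emph{open} if $\sigma$ does not satisfy it through a star.
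Its \emph{true variables} are those whose literal in it is true under $\sigma$.
An open clause is
\begin{itemize}
\item \emph{shared} if it has at least two true variables,
\item \emph{critical} if it lies in $\Psi$ and has exactly one true variable, its \emph{owner},
\item \emph{extra} if it was discarded in Step~1a and has at most one true variable.
\end{itemize}
Every open clause of $\Phi$ is of one of these kinds, and we ignore all other clauses from now on.

\begin{lemma}\label{Lem_two}
\textup{W.h.p.} Step~2b succeeds and there are at most $e^{-k/20}n$ extra clauses.
\end{lemma}
\begin{proof}
Given $\tau$, the formula $\Psi$ is a Poisson formula thinned by $\psi_C(\tau)$, and $y=y(\tau)$ tends to $p$ in probability.
The expected number of residual clauses is
$\frac{\omega n}k((1+y)^k-2+(1-y)^k)+o(pn)=(\xi+o(1))pn$.
Their first two star entries are uniformly random literals on the $yn$ stars.
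A random 2-SAT formula of density bounded below one is satisfiable \whp~\cite{CR}.

By Proposition~\ref{Prop_drift}, \whp\ at most $0.92n$ of the $2n$ literals are true under neither $\tau^0$ nor $\tau$.
A discarded clause has no true literal under $\tau^0$.
So given $(\Psi,\tau^0,\tau)$, the number of discarded clauses with at most one true variable under $\tau$ is Poisson with mean at most $\bar mk\cdot0.46^{k-1}+O_k(1)\le e^{-k/15}n$.
\end{proof}

Phase~3 changes a small set $Y\subset V'$.
A shared, critical or extra clause is \emph{endangered} if all its true variables lie in $Y$.
Let $J=\lceil4\omega^2\rceil$, $a_0=\dots=a_J=\lceil\nu/\omega\rceil$ and $a_{J+1}=\lceil k^{-1/4}n\rceil$.

\begin{itemize}
\item[3a.] For $j=0,\dots,J+1$, let the \emph{layer} $A_j$ consist of the first $a_j$ variables of $V'\setminus(A_0\cup\dots\cup A_{j-1})$ each of whose critical clauses has a false literal on $A_0\cup\dots\cup A_{j-1}$. Among the false entries of a critical clause that lie in layers, the first one in the lowest layer is its \emph{preferred} variable.
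\item[3b.] Order the clauses at random and start with the empty matching. Let $Y$ always be the set of matched variables. While there is an unmatched endangered clause, let $C$ be the first one and do the following.
\item[3c.] If $C$ is critical and has a preferred variable outside $Y$, match $C$ to it. Otherwise extend the matching along an augmenting path from $C$, in the graph that joins $C$ and the matched clauses to their variables in $V'$.
\item[3d.] Set each variable of $Y$ so as to satisfy its matched clause, keep $\sigma$ elsewhere, and output the result.
\end{itemize}

\begin{proposition}\label{Prop_repair}
\textup{W.h.p.} Phase~3 succeeds and ends with $|Y|\le e^{-\sqrt k/2}n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_alg}]
Suppose that $m/n\le r_k(1-\eps)$ with $0<\eps<1$, and let $\gamma=1-\eps/2$.
A $\Po(\bar m)$ variable exceeds $m$ \whp, so we can pad the input with random clauses to obtain a Poisson formula.
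\textup{W.h.p.} all phases succeed.
A clause that is not open is satisfied by a star, an endangered clause by its matched variable, and any other clause by a true variable outside $Y$.
Phases~1 and~2 take time $O_k(n)$, and Phase~3 takes time $O_k(n^2)$.
As $\eps$ is arbitrary for large $k$, the theorem follows.
\end{proof}

\section{Proof of Proposition~\ref{Prop_drift}}\label{Sec_drift}

\subsection{Outline}

Locally, $(\Psi,\tau^0)$ converges to the following tree.
Let $\Lambda=2^{k-1}\omega$ and draw the state of the root from $\pi$.
For each of its two literals generate $\Po(\Lambda)$ \emph{candidate} clauses.
Each has $k-1$ new variables with uniform signs and states drawn from $\pi$, and is kept with probability $\psi_C$.
Repeat this at the new variables.
Let $(q_+,q_-,q_*)$ be the conditional distribution of the root's state given the tree to depth $r$ and the states at depth $r$, and put
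$$\theta_r=\Erw[2\min(q_+,q_-)].$$

\begin{lemma}\label{Lem_tree}
One can choose $\xi$ so that for all large $k$ there is $r$ with $\theta_r\ge0.3$.
\end{lemma}

Fix such $\xi$ and $r$, and choose $K$ so that a variable is tame with probability at least $0.99$.
Each update in Step~1b is implemented by inverting a distribution function at an independent uniform number.

\begin{lemma}\label{Lem_infl}
Suppose we add or redraw one clause with its coin, or redraw the initial state, clock and random numbers of one variable.
Then the number of changes in $\tau$ has second moment $O_k(1)$.
\end{lemma}
\begin{proof}
Compare the two runs.
Let $\mathcal D$ consist of the variables within distance $3r+1$ of the modification in either formula, and of all variables on which the runs have differed so far.
Initially $\Erw|\mathcal D|^2=O_k(1)$.
An update adds at most $K$ elements to $\mathcal D$.
It can do so in two ways.
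First, the ball of radius $r$ around the tame centre may meet $\mathcal D$; each variable lies in at most $K$ such balls.
Second, the numbers of stars in the two runs may differ, which affects the outcome with probability $O_k(|\mathcal D|/n)$.
So $|\mathcal D|$ makes bounded jumps at rate $O_k(|\mathcal D|)$, and its second moment stays bounded up to time $400$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_drift}]
The mean of $\psi_C(\tau)$ over a uniform clause is $1-2^{1-k}+2^{-k}(1-y(\tau))^k$.
Hence $\mu$ is the conditional distribution of $\tau^0$ given $\Psi$.
The updates preserve $\mu$, which proves the first assertion.

Fix $\Psi$ and work in $L^2(\mu)$.
The update at $v$ is an orthogonal projection $P_v$, the identity if $v$ is not tame.
Let $\mathcal G=\sum_w(1-P_w)$, let $f(\tau)=\tau_v$ with $*$ read as $0$, and let $g=e^{-400\mathcal G}f$.
By the spectral theorem $\|g\|^2\le\langle f,g\rangle$ and $\|(1-P_v)g\|^2\le\langle g,\mathcal Gg\rangle\le1/(800e)$.
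Therefore
$$\langle f,g\rangle\le\|P_vf\|\,\|g\|+0.025\le\tfrac12\|P_vf\|^2+\tfrac12\langle f,g\rangle+0.025 .$$
As $n\to\infty$, an update weights a star by $\frac{2p}{1-p}\exp(\omega(1-p)^{k-1})$ relative to each truth value.
The posterior on the tree does the same, see~(\ref{eqBayes}) below.
Since $\Erw(q_+-q_-)^2\le1-\theta_r$, the average of $\|P_vf\|^2$ over $\Psi$ is at most $0.72$.
Thus $\Erw[f(\tau^0)f(\tau)]\le0.77$, and the expected number of variables with opposite values is at least $0.11n$.
Its variance is $O_k(n)$ by Lemma~\ref{Lem_infl} and the Efron--Stein inequality.
\end{proof}

\subsection{Proof of Lemma~\ref{Lem_tree}}

Consider a candidate clause at the root.
Let $F_j$ and $S_j$ be the probabilities that its $j$th new literal is false or a star, given the observations in the subtree below it.
Given these observations, the clause is kept with probability
$$L_{\rm t}=1,\qquad L_*=1-\prod_j(F_j+S_j/2),\qquad L_{\rm f}=1-2\prod_j(F_j+S_j/2)+\prod_jF_j,$$
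according as the root's literal is true, a star or false.
So given the root's state, the observed clauses form two independent Poisson processes, one per literal, obtained by thinning the candidates with these probabilities.
We have $\Lambda\Erw[L_{\rm t}+L_{\rm f}-2L_*]=\omega(1-p)^{k-1}$.
If $q_*>0$, Bayes' formula gives
\begin{equation}\label{eqBayes}
x:=\frac{2q_+}{q_*}=\frac1{u_k}\prod_{+}\frac1{L_*}\prod_{-}\frac{L_{\rm f}}{L_*},\qquad
u_k=\frac p{1-p}\,e^{\omega(1-p)^{k-1}},
\end{equation}
where the products run over the clauses containing the positive and the negative literal.
A symmetric formula holds for $y:=2q_-/q_*$.
If $q_*=0$, then some clause has all its other literals known to be false, so the root's value is known.
As $k\to\infty$ we have $u_k\to u:=\xi e^{\gamma-\xi}$, and $-\ln u\ge1-\gamma>0$.

Define laws $\cL_r$ on $[0,\infty)^2$ as follows.
Let $\cL_0$ be the point mass at $(0,0)$.
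Take a Poisson process $(x_i,y_i)$ with intensity $\xi(1+x)\cL_r$, put
\begin{equation}\label{eqPN}
P=\sum_i\ln\frac{2+x_i+y_i}{1+x_i},\qquad N=\sum_i\ln\frac{1+x_i}{x_i}\in[0,\infty],
\end{equation}
and let $(P',N')$ be an independent copy.
Then $\cL_{r+1}$ is the law of $(e^{P-N'}/u,\,e^{P'-N}/u)$.

\begin{lemma}\label{Lem_limit}
For fixed $r$ and $k\to\infty$, the law of $(x,y)$ given that the root is a star converges weakly to $\cL_r$.
\end{lemma}
\begin{proof}
Let $\Xi_r$ be $k\omega$ times the law of $(x,y)$ on the event $q_*>0$.
It equals $\xi(1+(x+y)/2)$ times the law in the statement.
We show by induction that $\Xi_r$ converges weakly to $\xi(1+(x+y)/2)\cL_r$, a measure of finite mass $X_r$.
This is clear for $r=0$.

Clauses with a literal known to be true have all factors equal to one, so we ignore them.
Candidates with two or more undetermined variables have total intensity $O(X_r^2/\omega)\to0$.
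Those with exactly one have intensity $(2+o(1))\Xi_r$.
For them $L_*=(1+x)/(2+x+y)$ and $L_{\rm f}=x/(2+x+y)$.
If the root is a star, the kept ones therefore have limiting intensity $\xi(1+x)\cL_r$, and no clause has all other literals known to be false.
So~(\ref{eqBayes}) gives convergence to $\cL_{r+1}$.

It remains to check the total mass.
That of $\Xi_{r+1}$ is $\xi+k\omega(1-p)\exp(-\omega+X_r+o(1))\to\xi+e^{X_r-\gamma}$.
That of the proposed limit is $\xi+(\xi/u)\Erw[e^P]\Erw[e^{-N}]=\xi+(\xi/u)e^{X_r-\xi}$, which is the same.
\end{proof}

\begin{lemma}\label{Lem_log}
If $\xi$ is close enough to one, then $\xi\,\Erw\min(x,y)>100$ under $\cL_r$ for some $r$.
\end{lemma}
\begin{proof}
Let $h_r=\cL_r(x=0)$.
Then $h_{r+1}=1-e^{-\xi h_r}\le\xi h_r$, so $h_r\to0$.
In the sums~(\ref{eqPN}) that define $\cL_r$, let $\tilde P,\tilde N$ be the parts with $x_i>0$.
Conditioned on $N<\infty$, the pair $(P,N)$ is distributed as $(\tilde P,\tilde N)$.
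Put $b_r=\Erw\tilde N$ and $\ell_r=-\ln u+\Erw[\tilde P-\tilde N]$, and write $\ln^-x=\max(0,-\ln x)$.
Since $x\ge e^{-N'}$, while $y=0$ means $N=\infty$, under $\cL_r$ we have
$$\Erw[\ln^-x;\,x>0]\le b_r,\qquad \Erw[\ln^-x;\,y=0<x]\le h_rb_r,\qquad \Erw[\tfrac12\ln(xy);\,xy>0]=(1-h_r)^2\ell_r .$$
The inequality $(1+x)\ln(1+1/x)\le\ln^-x+2$ gives $b_{r+1}\le\xi(b_r+2)$.
As $b_1=0$, we get $b_r\le2/(1-\xi)$.

Next, $\ell_{r+1}=-\ln u+\xi\,\Erw[\varphi(x,y);\,x>0]$, where
$$\varphi(x,y)=(1+x)\ln\frac{x(2+x+y)}{(1+x)^2}\ge-\ln^-x-2 .$$
For $x,y>0$ and $Z=2+x+y$ we have the key inequality
$$\varphi(x,y)+\varphi(y,x)-\ln(xy)=x\ln\frac{xZ}{(1+x)^2}+y\ln\frac{yZ}{(1+y)^2}+2\ln\frac Z{(1+x)(1+y)}\ge0 .$$
Indeed, the middle expression is $Z$ times the mutual information of two bits with joint law $Z^{-1}\big(\begin{smallmatrix}x&1\\1&y\end{smallmatrix}\big)$.
Since $\cL_r$ is symmetric, it follows that
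$$\ell_{r+1}\ge1-\gamma+\xi(1-h_r)^2\ell_r-h_r(b_r+2).$$
Hence $\liminf\ell_r\ge(1-\gamma)/(1-\xi)$.

Let $\varpi_{ij}$ be the law of $(\lfloor\tilde P\rfloor,\lfloor\tilde N\rfloor)$.
Its entropy $H$ is at most $2+2\ln(1+\ell_r+b_r)$ once $\ell_r\ge0$, because both means are at most $\ell_r+b_r$.
Restricting to the event that both copies fall in the same cell and using Jensen's inequality, we obtain
$$\frac{\Erw\min(x,y)}{(1-h_r)^2}\ge\frac1u\sum_{i,j}\varpi_{ij}^2e^{i-j-1}\ge e^{\ell_r-2-H}\ge\frac{e^{\ell_r-4}}{(1+\ell_r+b_r)^2}.$$
For large $r$ we have $\ell_r\ge(1-\gamma)/(2(1-\xi))$, and so $b_r\le4\ell_r/(1-\gamma)$.
Thus the right hand side is as large as we like if $\xi$ is close to one.
\end{proof}

The last step is a comparison with an erasure channel, in the spirit of~\cite{Sly}.

\begin{lemma}\label{Lem_erase}
We have $\theta_{r+1}\ge\frac13\exp\big(-\omega(1-\theta_r/2+p)^{k-1}\big)$.
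\end{lemma}
\begin{proof}
The \emph{overlap} of two laws is one minus their total variation distance.
The laws of the depth $r$ observation given the states $1$ and $-1$ have overlap $\theta_r/(1-p)$.
So this observation can be simulated from one that erases a truth value with that probability and otherwise reveals the state.
It suffices to bound the overlap at the root when each child is observed in this more informative way.

Now every candidate has $L_{\rm f}=0$ or $L_{\rm f}\ge1/2$.
The candidates of the first type contribute the factor $\exp(-\Lambda\pr[L_{\rm f}=0])$ to the overlap.
For those of the second type, the Hellinger affinity of the two laws is $\exp(-\Lambda\Erw[(1-\sqrt{L_{\rm f}})^2;L_{\rm f}>0])$, and the overlap is at least half its square.
Since $2(1-\sqrt L)^2\le(1-L)^2$ for $L\ge1/2$, the total overlap is at least $\frac12\exp(-\Lambda\Erw(1-L_{\rm f})^2)$.
Finally, $1-L_{\rm f}$ vanishes if some literal is known to be true, and is at most $2^{-j}$ if $j$ literals are erased.
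Hence $\Erw(1-L_{\rm f})^2\le2^{1-k}(1-\theta_r/2+p)^{k-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem_tree}]
Let $z_r=k\omega\theta_r$.
This is $\xi$ times the mean of $\min(x,y)$ given that the root is a star.
By Lemmas~\ref{Lem_limit} and~\ref{Lem_log} there is a fixed $r$ with $z_r\ge100$ for all large $k$.
Whenever $z_r\ge100$, Lemma~\ref{Lem_erase} and~(\ref{eqomega}) give $z_{r+1}\ge\frac19\exp(\omega(1-e^{-0.4z_r/\omega}))$.
This is at least $2z_r$ if $z_r\le\omega$, and at least $\omega^3$ if $z_r\ge\omega$.
Once $z_r\ge\omega^3$, Lemma~\ref{Lem_erase} gives $\theta_{r+1}\ge0.3$.
\end{proof}

\section{Proof of Proposition~\ref{Prop_repair}}\label{Sec_repair}

Let $\delta=e^{-\sqrt k/2}$.
Condition on $\tau$ and on the residual clauses, and hence on $\sigma$.
Let $\Pi'$ be the set of open clauses of $\Pi$ with at most one true variable.
The critical clauses, the shared clauses and $\Pi'$ are then independent Poisson processes.
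Call a critical clause \emph{bad} if it has no preferred variable or its owner has more than $k$ critical clauses.

\begin{lemma}\label{Lem_layers}
\textup{W.h.p.} Step~3a succeeds and at most $\delta^2n$ critical clauses are bad.
\end{lemma}
\begin{proof}
For each $x\in V'$ and each $j$, record how many critical clauses of $x$ have their lowest false entry in $A_j$, and how many avoid all layers.
The layers are determined by these records.
A given collection of records specifies the numbers of clauses in disjoint sets whose weights depend only on the sizes of the layers.
So we may generate the records from independent, identically distributed families of Poisson variables, one for each $x$.
The mean number of critical clauses of $x$ that avoid layers of total size $z\nu$ is at most $\omega(1-z/(k\omega))^{k-1}+O_k(1/n)$.
Hence \whp\ at least
$$(1-o(1))\,\nu\exp\big(\omega-\gamma-\omega(1-z/(k\omega))^{k-1}\big)$$
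variables have no such clause.

For $z\le\omega^{1/3}$ this is $(1-o(1))e^{z-\gamma}\nu\ge(1-o(1))e^{1-\gamma}\max(z,1/e)\nu$.
For $\omega^{1/3}\le z\le5\omega$ it is at least $e^{z/6-2}\nu$.
In both cases it exceeds $z\nu+a_0$, so $A_0,\dots,A_J$ exist.
Their total size is at least $4\omega\nu$, which makes at least $k^{-0.1}n$ variables eligible.
So $A_{J+1}$ exists too.
The mean number of bad clauses per variable is at most $2\omega(1-k^{-1/4})^{k-1}+e^{-k}\le\delta^2/2$, and the law of large numbers completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_repair}]
An open clause has more than $k/2$ entries in $V'$.
By Lemma~\ref{Lem_exp} and Hall's theorem, the augmenting paths exist during the first $n/k$ steps \whp

The extra clauses depend on $\tau^0$, so we treat them by a union bound.
\textup{W.h.p.} $|\Pi'|\le kn$, and by Lemma~\ref{Lem_two} they form one of at most $\exp(e^{-k/30}n)$ subsets of $\Pi'$ of size at most $e^{-k/20}n$.
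Fix such a subset and consider the first $\lfloor\delta n\rfloor$ steps of Phase~3 with it as the set of extra clauses.

\emph{Shared clauses.}
Condition on all other clauses, and reveal the shared ones only when they become endangered.
Each step exposes a new part of a Poisson process.
The total intensity exposed is at most $2\bar m\binom k2(\delta/2)^2((1+\delta)/2)^{k-2}\le2k\omega\delta^2n$.
So at most $k^2\delta^2n$ shared clauses become endangered, except with probability $e^{-\delta^2n}$.

\emph{Collisions.}
A collision is a step whose clause has a preferred variable that already lies in $Y$.
Condition on everything except the identities, within their layers, of the false entries of the critical clauses.
Changing these entries within their layers affects neither the layers nor the true variables of any clause.
So they are independent and uniform within their layers, and we need to reveal them only when their clause is processed.
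Each step is thus a collision with conditional probability at most $\delta n/a_0$.
There are at most $k^2\delta^2n$ collisions, except with probability $e^{-\delta^2n}$.

As $\delta^2=e^{-\sqrt k}$ is much larger than $e^{-k/30}$, both bounds hold \whp\ for all subsets at once.
Call a step \emph{regular} if its clause is critical and not bad, and it is not a collision.
At most $3k^2\delta^2n$ steps are irregular.
Give the variables of $A_j$ rank $j$, and all others rank $J+2$.
Let the parent of a regular step be the step that put the owner of its clause into $Y$.
A step has at most $k$ children, and each child adds a variable of strictly smaller rank.
Hence the number of steps is at most $3k^2\delta^2n\cdot k^{J+3}<\lfloor\delta n\rfloor$, because $J=O(\ln^2k)$.
So the loop has ended by then.
\end{proof}

\section{Proof of Theorem~\ref{Thm_ld}}\label{Sec_ld}

\subsection{Outline}

\begin{proof}[Proof of Theorem~\ref{Thm_ld}, part 1]
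The seed consists of the padding and all random choices of \Drift.
In Step~2b we may begin by applying the pure literal rule in parallel rounds.
A star survives $L$ rounds only if an implication path of length $L$ starts at it.
The 2-SAT formula has density below one, so for a large constant $L$ at most $\eta\nu/8$ stars survive \whp\
Let $\sigma'_x$ be the value of $x$ after $L$ rounds.
Put $\sigma'_x=1$ instead if $x$ survives, or if more than $K'$ variables lie within distance $2L+2$ of $x$ in $\Phi\cup\Phi'$.
For a large constant $K'$, \whp\ $\sigma'$ differs from the output of \Drift\ in at most $\eta\nu/2$ variables.

Each entry of $\tau$ influences at most $K'$ entries of $\sigma'$.
By Lemma~\ref{Lem_infl}, redrawing one input clause changes $O_k(1)$ entries of $\sigma'$ in expectation.
By~(\ref{eqES}), the part of $\sigma'$ of degree above $D$ in the input clauses has mean squared norm $O_k(n/D)$.
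Let $f$ be twice the remaining part.
Then $\Erw\|f\|^2\le4n$, and $\sigma'_xf_x\ge1$ for all but an expected $O_k(n/D)$ variables.
\end{proof}

For the rest of the paper fix $1<\gamma\le3/2$.
For $A\subset V$ call $\|A\|=|A|/\nu$ its \emph{mass}, and let $d$ be the Hamming distance divided by $\nu$.
Consider formulas $\Phi^0,\dots,\Phi^J$ with $\lceil\bar m\rceil$ clauses, where now $J\le n^2$ is arbitrary.
The first is uniformly random, and each of the others arises from its predecessor by redrawing the clauses in a prescribed set of positions.
A \emph{route} is a sequence of assignments $\chi^0,\dots,\chi^J$ with the following properties.
\begin{itemize}
\item[\bf R1] $\chi^t$ violates at most $n/k^2$ clauses of $\Phi^t$.
\item[\bf R2] $d(\chi^{t-1},\chi^t)\le\eta$.
\item[\bf R3] If $d(\chi^t,\chi^{t'})\le\omega^{1/4}$, then at most $\omega^{-1/4}\bar m$ positions are redrawn between times $t$ and $t'$.
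\item[\bf R4] Some $K$ of the $\chi^t$ have pairwise Hamming distance at least $n/3$.
\end{itemize}

\begin{proposition}\label{Prop_route}
There are $\eta>0$ and $K$, depending only on $\gamma$, such that for large $k$ a route exists with probability at most $e^{-n/4}$.
\end{proposition}

The following deduction treats success and stability together along a reversible chain, as in~\cite{HS}.

\begin{proof}[Proof of Theorem~\ref{Thm_ld}, part 2]
Assume $\eps\le1$, let $\gamma=1+\eps/2$, and take $\eta,K$ from Proposition~\ref{Prop_route}.
We apply that proposition to the first $\lceil\bar m\rceil$ clauses, and bound the probability $P$ that $f$ $(\eta/8)$-solves $\Phi$.
By conditioning on the seed and Jensen's inequality we may assume that $f$ is deterministic and $\Gamma D\le n$.
Let $\sigma(\Phi)$ be an assignment that witnesses success, and arbitrary if there is none.

For $\zeta\in\{\pm1\}^V$ let $\zeta\Phi$ be $\Phi$ with the literals of $x$ negated whenever $\zeta_x=-1$.
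Run the stationary chain on pairs $u=(\Phi,\zeta)$ that redraws each clause and each sign with probability $\vartheta=(\Gamma Dn)^{-1/2}$.
Let $\chi(u)$ be the coordinatewise product of $\zeta$ and $\sigma(\zeta\Phi)$.
Call a step $(u,u')$ \emph{good} if $f$ succeeds on both $\zeta\Phi$ and $\zeta'\Phi'$, and $d(\chi(u),\chi(u'))\le\eta$.
Let $Q$ be the probability of this.

The transition kernel is positive semidefinite, so $f$ succeeds at both ends with probability at least $P^2$.
In that case the Hamming distance between $\chi(u)$ and $\chi(u')$ is at most
$\eta\nu/2+\frac14\|f(\zeta\Phi)-f(\zeta'\Phi')\|^2+\frac14\|\zeta-\zeta'\|^2$.
The map $u\mapsto f(\zeta\Phi)$ has degree $D$ in the clauses and degree $kD$ in the signs.
Hence~(\ref{eqES}) and Markov's inequality give $Q\ge P^2-O_k(\vartheta\Gamma D)$.

Let $J_1=\lceil\ln(40(kr+1))/\vartheta\rceil$, and let $J$ be the least power of two above $KJ_1$.
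The kernel $\mathcal A$ of good steps is self-adjoint, so $\langle1,\mathcal A^{2i}1\rangle=\|\mathcal A^i1\|^2\ge\langle1,\mathcal A^i1\rangle^2$.
Thus $J$ consecutive steps are all good with probability at least $Q^J$.
In this event the assignments $\chi^t=\chi(u^t)$ satisfy R1 and R2.
We check that R3 and R4 then also hold, up to an event of probability $e^{-\Omega_k(n)}$.

For R3, the clauses redrawn after time $t$ are independent of $\chi^t$.
At most $\exp(2\omega^{5/4}\nu)$ assignments lie within distance $\omega^{1/4}$ of $\chi^t$.
By~(\ref{eqtails}), each violates at most $n/k^2$ out of $\omega^{-1/4}\bar m$ fresh clauses with probability at most $\exp(-\omega^{7/4}\nu/2)$.

For R4, take times $t'\ge t+J_1$.
Except with probability $e^{-\Omega_k(n)}$, at least $0.9n$ variables have their sign redrawn between $t$ and $t'$ and occur in no clause that survives this period.
Their signs at time $t'$ are uniform and independent of $(u^t,\zeta^{t'}\Phi^{t'})$.
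So $\chi^t$ and $\chi^{t'}$ differ in at least $n/3$ variables, with the same exception.

Proposition~\ref{Prop_route} now gives $Q^J\le e^{-\Omega_k(n)}$, whence $Q=O_k(1/(\vartheta n))$ and $P^2=O_k(\sqrt{\Gamma D/n})$.
\end{proof}

It remains to prove Proposition~\ref{Prop_route}.
We select boundedly many points from a route, describe them cheaply, and apply the first moment method.

\subsection{Selecting points}

Let $b$ be a large constant depending on $\gamma$, and let $\eta$ be small in terms of $b$.
Constants in $O(\cdot)$ are absolute, and those in $O_b(\cdot)$ depend only on $b$.
Let $W=2^{h_0}$ and $R$ be the least powers of two above $b^3$ and $\omega^4$, and put
$$s=Wb,\qquad\lambda_h=2^{h/10}b .$$
The \emph{level} $h(\ell)$ of an index $0<\ell<R$ is the largest $h$ such that $2^h$ divides $\ell$, and $h(0)=\log_2R$.
Put $\ell^-=\ell-2^{h(\ell)}$.
Then $h(\ell^-)>h(\ell)$, and the intervals $[\ell^-,\ell]$ of indices of equal level are disjoint.

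The selection proceeds in \emph{stages}.
A stage is given a piece of the route, read in either direction, whose ends have distance at least $\omega^6$.
It selects points $\sigma^0,\dots,\sigma^{R-1}$, where $\sigma^0$ is the first point of the piece.
Within a stage we write assignments as $0/1$ vectors with $\sigma^0=0$.
A variable $x$ is \emph{born} at the least $\ell$ with $\sigma^\ell_x=1$.
Let $G_\ell$ be the set born at $\ell$ and $a_\ell=\|G_\ell\|$.

Some indices will be declared \emph{certified}.
For these, $Q_\ell$ is the subcube of assignments that agree with $\sigma^\ell$ outside $G_\ell$, and the variables of $G_\ell$ are \emph{free} in $Q_\ell$.
For all others $Q_\ell=\{\sigma^\ell\}$.
Let $I\subset V$ contain each variable independently with probability $1-e^{-k/n}$, so that it misses a set $A$ with probability $e^{-\|A\|/\omega}$.
Define
$$g_\ell(\rho)=\omega\,\pr\big[\text{no point of $Q_0\cup\dots\cup Q_{\ell-1}$ agrees with $\rho$ on $I$}\big].$$
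This event is increasing in $I$, and $g_\ell$ is $1$-Lipschitz with respect to $d$.

The \emph{pattern} of a clause is the assignment of its variables that violates it.
A stage disregards every clause whose pattern differs in at most one variable from a point selected in an earlier stage.
We split the indices into \emph{blocks} of $W$ consecutive ones, call the first index of a block its \emph{anchor}, and treat the blocks in order.
\begin{itemize}
\item[\bf S1] For an anchor $\ell>0$, let $\sigma^\ell$ be the last point of the piece with $g_\ell\le\lambda_{h(\ell)}$.
The \emph{segment} of a block runs from its anchor's point to the first later point at distance at least $s$ from it.
\item[\bf S2] Let $\sigma$ be a point of the segment, and let $x\ne y$ be $1$ in $\sigma$ and $0$ in all points selected up to the anchor.
An \emph{arc} $x\to y$ of $\sigma$ is a clause, present throughout the segment, that contains $x$ and $y$ and whose pattern is $\sigma$ with $y$ reset to $0$.
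A point $\rho$ \emph{cuts} the arc if $\rho_x=1$ and $\rho_y=0$.
If some point $\rho$ of the segment cuts at least $\nu/\sqrt{\ln\omega}$ arcs of some $\sigma$, the block is \emph{special}.
Its next two points are then $\sigma$ and $\rho$, and the remaining ones repeat $\rho$.
\item[\bf S3] Otherwise the block is \emph{regular}.
Its remaining indices $\ell$ are certified, and $\sigma^\ell$ is the last point of the segment with $g_\ell\le\lambda_{h(\ell)}$.
Once the end of the segment is reached, it is repeated.
\end{itemize}

Call $\ell>0$ \emph{ordinary} if $\sigma^\ell$ is chosen in S1 or S3 and is not a repetition.
Then $\omega(1-e^{-a_\ell/\omega})\le g_\ell(\sigma^\ell)\le\lambda_{h(\ell)}$, so $a_\ell\le2\lambda_{h(\ell)}$.
The two points chosen in S2 have $a_\ell\le s+1$ and $g_\ell(\sigma^\ell)\le s+1$.
Hence $\sum_\ell a_\ell=O(Rb)$.
So all $Q_\ell$ stay within distance $O(Rb)$ of $\sigma^0$, the far end of the piece always has $g_\ell\ge\omega/2$, and the procedure is well defined.
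By R2 an ordinary point lies strictly after all earlier selected points.
Since we always take last points,
\begin{equation}\label{eqhyst}
g_p(\sigma^\ell)>\lambda_{h(p)}\quad\text{if $\ell$ is ordinary and $p<\ell$ is an anchor or lies in the block of $\ell$.}
\end{equation}
The same holds for the two points chosen in S2 if $p<\ell$ is an anchor.

\subsection{Describing a stage}

For the restriction of a selected point $\sigma^\ell$ to $I$, let $\alpha$ be the latest birth index of a variable that is $1$ in it, or $0$ if there is none.
Let $\phi$ be the least $p$ such that it is also the restriction of a point of $Q_p$.
Both depend only on the restriction, and $\alpha\le\phi\le\ell$.
Call the restriction \emph{bent} if $\alpha<\phi$.
Let $X$ be $\omega^2$ times the expected number of distinct bent restrictions of $\sigma^0,\dots,\sigma^{R-1}$.
For the restriction of $\sigma^\ell$ put
$$X_\ell=\omega^2\,\pr[\alpha<\phi=\ell],\qquad Y_\ell=\omega^2\,\pr[\alpha<\phi,\ \phi\ge\ell^-].$$
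Restrictions with different $\phi$ are distinct.
Hence $\sum_\ell X_\ell\le X$, and $\sum_{h(\ell)=h}Y_\ell\le X$ for each $h$.
Moreover,
\begin{equation}\label{eqg}
g_\ell(\sigma^\ell)=\omega(1-e^{-a_\ell/\omega})+X_\ell/\omega .
\end{equation}

We give each $\ell>0$ a \emph{parent} $p\in[\ell^-,\ell)$.
A variable $x$ \emph{changes} at $\ell$ if it is born before $\ell$, is not free in $Q_p$, and has $\sigma^\ell_x\ne\sigma^p_x$.
Let $d_\ell$ be the mass of these variables.
If $\ell$ is not ordinary, its parent is $\ell-1$.
Then $d_\ell\le2s+2$ for the two points of S2, and $d_\ell=0$ for repetitions.
Ordinary indices get their parent from the next lemma.

\begin{lemma}\label{Lem_parent}
Let $\ell$ be ordinary of level $h$, and let $\delta=\sqrt{\lambda_h}$.
Then some parent gives $d_\ell\le\delta+8(h+3)Y_\ell/\delta$.
\end{lemma}
\begin{proof}
Suppose first that $Y_\ell\ge\omega\delta/8$.
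Let $t$ be the least distance from $\sigma^\ell$ to a subcube $Q_p$ with $\ell^-\le p<\ell$.
Harris' inequality and~(\ref{eqhyst}) give
$\lambda_h\ge g_\ell(\sigma^\ell)\ge\lambda_{h+1}(1-2^he^{-t/\omega})$.
Thus $t\le\omega(h+3)$, and the nearest subcube will do.

Now let $Y_\ell<\omega\delta/8$.
By~(\ref{eqhyst}),
$\omega\,\pr[\ell^-\le\alpha<\ell]\ge\lambda_{h+1}-\lambda_h-Y_\ell/\omega\ge\delta$.
So the ones of $\sigma^\ell$ born in $[\ell^-,\ell)$ have mass at least $\delta$, unless $\ell^-=0$, in which case a smaller mass lets us take the parent $0$.
Let $p_0\ge\ell^-$ be maximal such that the ones born in $[p_0,\ell)$ have mass at least $\delta$.
Then $\omega\,\pr[p_0\le\alpha<\ell]\ge\delta/2$.

For $p_0\le p<\ell$ let $D_p$ be the set of variables born by index $p$ and not free in $Q_p$ on which $\sigma^\ell$ and $\sigma^p$ differ.
The event $\alpha=p$ is independent of $I\cap D_p$.
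If it occurs and $I$ meets $D_p$, the restriction is bent.
Therefore
$$Y_\ell\ge\omega^2\sum_{p_0\le p<\ell}\pr[\alpha=p]\,\big(1-e^{-\|D_p\|/\omega}\big).$$
Some $p$ thus has $1-e^{-\|D_p\|/\omega}\le2Y_\ell/(\omega\delta)\le1/4$, and so $\|D_p\|\le4Y_\ell/\delta$.
The other changes relative to this $p$ are ones of $\sigma^\ell$ born in $(p,\ell)$, of mass less than $\delta$.
\end{proof}

The \emph{lag} of a change of $x$ at $\ell$ is $\ell$ minus the index of the previous change of $x$, or of its birth if there is none.
Let $\Delta=\nu^{-1}\sum\ln(b\cdot\mathrm{lag}^2)$, summed over all changes.
Let $Z$ be the number of special blocks, and $M$ the sum of $a_\ell$ over certified $\ell$.

\begin{lemma}\label{Lem_cost}
We have $\Delta\le O(\ln b)\,(R\sqrt b+X/\sqrt b)+O_b(Z)$ and $M+X+\Delta+sZ\ge Rb/2$.
\end{lemma}
\begin{proof}
Let $j>h(\ell)$, and let $w_{\ell j}$ be the mass of the variables that change at $\ell$ with lag at least $2^j$.
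Let $p=2^j\lfloor\ell/2^j\rfloor$, which has level at least $j$.
All indices in $(p,\ell]$ have parents at least $p$.
So each such variable is constant on $Q_p\cup\dots\cup Q_{\ell-1}$ and takes the other value in $\sigma^\ell$.
Condition on $I$ missing $G_\ell$ and apply Harris' inequality.
If~(\ref{eqhyst}) holds for $p$ and $\ell$, then together with~(\ref{eqg}) we obtain
$$X_\ell/\omega\ge\big(\lambda_j-g_\ell(\sigma^\ell)+X_\ell/\omega\big)\big(1-e^{-w_{\ell j}/\omega}\big).$$
Hence $w_{\ell j}\le X_\ell/(\lambda_j-g_\ell(\sigma^\ell))$ whenever the denominator is positive.
For ordinary $\ell$ this gives $w_{\ell j}=O(X_\ell/\lambda_j)$ for all $j>h(\ell)$.
For the points of S2 it gives the same once $\lambda_j\ge2s+2$, because $p$ is then an anchor; their smaller $j$ contribute $O_b(1)$.
Now
$$\Delta\le O(\ln b)\sum_\ell\Big[(h(\ell)+1)d_\ell+\sum_{j>h(\ell)}w_{\ell j}\Big].$$
At most $R2^{-h}$ indices have level $h$.
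The first assertion follows from Lemma~\ref{Lem_parent} by summing over the levels.

For the second, consider a regular block.
If it does not reach the end of its segment, each of its $W-1$ certified indices has $a_\ell+X_\ell\ge g_\ell(\sigma^\ell)\ge b-\eta$.
If it does, then variables of mass at least $s$ are born or change in it.
So every block, special or not, contributes at least $s/2$ to the left hand side.
\end{proof}

The \emph{children} of a certified index $p$ are the indices of the same block with parent $p$.
Their values split $G_p$ into \emph{classes}.
For uncertified $p$, the set $G_p$ is a single class.
The children have distinct levels, and if the highest is $h$, there are at most $2^{h+1}$ classes.
So a stage has at most $R(1+h_0)=O(R\ln b)$ classes.

The stage is determined by $\sigma^0$, the block types, the parents, the classes, the changes, and the values of each anchor on the free variables of its parent.
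The last item involves at most $2\lambda_{h_0}\nu R/W\le R\nu$ bits.
The sum of $\prod(b\cdot\mathrm{lag}^2)^{-1}$ over all finite sequences of lags is at most $e^{4/b}$, and the born variables have mass $O(Rb)$.
Consequently, given $\sigma^0$, the block types, the parents, the sizes of the classes and $\lceil\Delta\rceil$, the number of possible stages is at most
\begin{equation}\label{eqcount}
\exp\Big(\nu\Big[\sum_{\text{classes }C}\|C\|\ln\frac{ek\omega}{\|C\|}+\Delta+O(R)\Big]\Big).
\end{equation}

\subsection{Proof of Proposition~\ref{Prop_route}}

\paragraph{The stages.}
We run $T=\lceil4k\omega/((\gamma-1)Rb)\rceil$ stages.
The first starts at one of the $K$ points from R4 and heads for another.
For each later stage, choose one of these $K$ points at Hamming distance at least $n/10$ from all points selected so far.
Follow the route from a selected point to this target, and start the piece just after its last visit to within distance $\omega^3$ of a selected point.

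Such a target exists.
The starting points of the stages are connected by links of length $O(Rb)$.
If the selected points came within $n/10$ of all $K$ targets, each of the $K$ disjoint open Hamming balls of radius $n/6$ around the targets would contain $\Omega(k\omega/(Rb))$ starting points.
This is impossible if $K$ is a large multiple of $1/(\gamma-1)$.

Points from different stages are more than $\omega^3$ apart.
A random $k$-tuple contains at most two variables on which two such points differ with probability at most $e^{-\omega^2/2}$.
Every clause considered below has a pattern within one variable of a point of its stage.
So different stages use disjoint sets of clauses, and the disregarded clauses cost each stage a weight of only $o(\nu)$.

\paragraph{The probability of a given selection.}
Fix the selected points with their block types and parents, their times, and the times at which the segments end.
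The clauses ever drawn fall into $O_k(1)$ groups according to the listed times at which they are present.
Replacing the size of each group by a Poisson variable of the same mean changes our upper bounds by a factor $n^{O_k(1)}$.
After that, disjoint sets of possible clauses behave independently.
By R3, the clauses present throughout a segment have a $1-o(1)$ fraction of the full intensity.
In each stage three kinds of events must occur.

\emph{(a) Special blocks.}
An arc of $\sigma$ that is cut by $\rho$ is either violated by $\rho$, or contains a third variable on which $\sigma$ and $\rho$ differ.
Clauses of the second type have weight $O_b(\nu/\omega)$.
By R1 at least $\nu/(2\sqrt{\ln\omega})$ of them are present.
By~(\ref{eqtails}) this has probability at most $\exp(-\nu\sqrt{\ln\omega}/3)$.

\emph{(b) Excluded clauses.}
Consider the clauses that are violated by some $\sigma^\ell$ and meet $G_\ell$, and those whose pattern is a bent restriction of a selected point.
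Omit the clauses used in (a).
The born variables in a uniform $k$-tuple can be coupled to agree with those in $I$ except with probability $\omega^{O(1)}/k$.
So these clauses have weight at least
$$\nu\Big[\sum_\ell\omega^2(1-e^{-a_\ell/\omega})+X-O(R)\Big].$$
Examine each of them at the time of a point that violates it.
By R1 at most $Rn/k^2$ are present.
By~(\ref{eqtails}) with $z=\ln k$, this has probability at most
$\exp(-\nu[\sum_\ell(\omega a_\ell-a_\ell^2/2)+X-O(R)])$.

\emph{(c) Certified indices.}
For certified $p$, the arcs of $\sigma^p$ with exactly two entries in $G_p$ form a random digraph on $G_p$.
Each ordered pair has intensity at most $1/\nu$, and the total intensity falls short of this by $o(\nu)$.
Let $\mathcal A_p$ be the following event: $G_p$ can be split into an ordered list of chunks of mass at most $2\eta$, such that at most $\eta\nu$ arcs point to a later chunk or are cut by a child of $p$.

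This event occurs.
Walk along the segment from the anchor to $\sigma^p$.
Whenever the current point has ones of mass at least $\eta$ in the part of $G_p$ not yet in a chunk, make these ones the next chunk.
What is left at the end is the last chunk.
By R2 the chunks have mass at most $2\eta$.
An arc to a later chunk is cut by the point that created the chunk of its tail.
Only $O_b(1/\eta)$ points and children are involved, and as the block is regular, each cuts fewer than $\nu/\sqrt{\ln\omega}$ arcs.

\begin{lemma}\label{Lem_acyc}
With $a=a_p$ and the sum running over the classes $C$ of $G_p$,
$$\pr[\mathcal A_p]\le\exp\Big(\nu\Big[1-\frac{a^2}2+\sum_C\|C\|\ln(1+\|C\|)\Big]\Big).$$
\end{lemma}
\begin{proof}
We have $a=O_b(1)$.
Let $\kappa$ be small in terms of $b$, and $\eta$ small in terms of $\kappa$.
Take a spanning forest of the arcs inside chunks, ignoring directions.
Its components have at most $2\eta\nu$ vertices.
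By a union bound over rooted forests, the probability that more than $\kappa\nu$ further arcs lie inside components is at most
$(1+2a)^{a\nu}(2e\eta a/\kappa)^{\kappa\nu}\le e^{-a^2\nu}$.

Otherwise, deleting at most $2\kappa\nu$ arcs leaves an acyclic digraph in which no arc is cut by a child.
Within each class, let every vertex that is not a sink point to its successor on a longest path inside the class.
The pointers determine the lengths of these paths, and remaining arcs inside a class strictly decrease the length.
Two vertices in different classes are separated by a child.
So given the pointers, at least one direction is ruled out for each pair of vertices.
These directions have total intensity at least $(a^2/2-o(1))\nu$ and carry at most $2\kappa\nu$ arcs.
By~(\ref{eqtails}) this has probability at most $\exp(\nu(1-a^2)/2)$, independently of the presence of the pointers.
Finally, the expected number of systems of pointers that are present is at most $\prod_C(1+\|C\|)^{|C|}$.
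\end{proof}

The clauses in (a) and (c) have $\alpha$ equal to the index of the point $\sigma$ or $\sigma^p$ in question.
Those in (c) are neither bent nor violated by $\sigma^p$.
Hence all these events concern disjoint sets of clauses, and their probabilities multiply.

\paragraph{The first moment.}
We multiply~(\ref{eqcount}) by the probabilities in (a), (b) and (c), take logarithms and divide by $\nu$.
Recall that $\ln(k\omega)=\omega-\gamma$.
A certified index contributes at most
$$1+\sum_C\|C\|\Big(1-\gamma+\ln\Big(1+\frac1{\|C\|}\Big)\Big)\le(1-\gamma)a_p+1+\#\{\text{classes of }G_p\}.$$
Any other index contributes at most $1+a_\ell^2/2$.
This sums to $O(R)$ over the anchors, because $W\ge b^3$, and to $O_b(1)$ over the rest of a special block.
The starting point of a later stage lies within distance $\omega^3+1$ of an earlier point, which costs $O(\omega^4)=O(R)$.
So the exponent of a stage is at most
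$$-(\gamma-1)M-X+\Delta+O(R\ln b)-Z\sqrt{\ln\omega}/4 .$$
By Lemma~\ref{Lem_cost}, for large $b$ and $k$ this is at most
$$-(\gamma-1)(M+X+\Delta+sZ)+O(R\sqrt b\ln b)\le-(\gamma-1)Rb/4 .$$
There are $2^n$ choices for the first starting point, and $n^{O_k(1)}$ choices for the times and all other parameters that we fixed.
Hence a route exists with probability at most
$$n^{O_k(1)}\,2^n\exp\big(-T(\gamma-1)Rb\,\nu/4\big)\le n^{O_k(1)}\,2^ne^{-n}\le e^{-n/4}.$$
This completes the proof of Proposition~\ref{Prop_route}. \qed

\begin{thebibliography}{99}
\bibitem{AC} D.~Achlioptas, A.~Coja-Oghlan: Algorithmic barriers from phase transitions. Proc.\ 49th FOCS (2008).
\bibitem{BH} G.~Bresler, B.~Huang: The algorithmic phase transition of random $k$-SAT for low degree polynomials. Proc.\ 62nd FOCS (2021). arXiv:2106.02129.
\bibitem{BS} L.~Budzynski, G.~Semerjian: Biased measures for random constraint satisfaction problems: larger interaction range and asymptotic expansion. arXiv:2007.10303.
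\bibitem{CR} V.~Chv\'atal, B.~Reed: Mick gets some (the odds are on his side). Proc.\ 33rd FOCS (1992).
\bibitem{CO} A.~Coja-Oghlan: A better algorithm for random $k$-SAT. SIAM J.\ Comput.\ 39 (2010).
\bibitem{DSS} J.~Ding, A.~Sly, N.~Sun: Proof of the satisfiability conjecture for large $k$. Ann.\ of Math.\ 196 (2022).
\bibitem{FS} A.~Frieze, S.~Suen: Analysis of two simple heuristics on a random instance of $k$-SAT. J.\ Algorithms 20 (1996).
\bibitem{GZ} A.~Galanis, X.~Zhang: Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185.
\bibitem{GS} D.~Gamarnik, M.~Sudan: Limits of local algorithms over sparse random graphs. Ann.\ Probab.\ 45 (2017).
\bibitem{HS} B.~Huang, M.~Sellke: Strong low degree hardness for stable local optima in spin glasses. arXiv:2501.06427.
\bibitem{KMRSZ} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian, L.~Zdeborov\'a: Gibbs states and the set of solutions of random constraint satisfaction problems. Proc.\ Natl.\ Acad.\ Sci.\ 104 (2007).
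\bibitem{MMW} E.~Maneva, E.~Mossel, M.~Wainwright: A new look at survey propagation and its generalizations. J.\ ACM 54 (2007).
\bibitem{OD} R.~O'Donnell: Analysis of Boolean functions. Cambridge University Press (2014).
\bibitem{Sem} G.~Semerjian: On the freezing of variables in random constraint satisfaction problems. J.\ Stat.\ Phys.\ 130 (2008).
\bibitem{Sly} A.~Sly: Reconstruction of random colourings. Comm.\ Math.\ Phys.\ 288 (2009).
\bibitem{WYYZ} C.~Wang, Y.~Yin, Y.~Yu, Y.~Zhang: Single-variable connectivity in random $k$-SAT. arXiv:2611.05981.
\end{thebibliography}

\end{document}
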